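# Sums of two smooth numbers and the Corrádi–Kátai conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every large integer $N$ is a sum of two $N^{o(1)}$-smooth numbers, which answers a question of Erdős. We also obtain the asymptotic number of representations by two $N^{\varepsilon}$-smooth numbers. The same argument proves the Corrádi–Kátai conjecture $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$, with a power of $\log N$ saved. The proof combines the dilation of typical integers by auxiliary primes with the matrix Khintchine inequality. It quotes the recently proved zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Let $P^+(n)$ be the largest prime factor of $n$, with $P^+(1)=1$. Call $n$ $y$-smooth if $P^+(n)\le y$. Let $\rho$ be Dickman's function and $\lambda$ Liouville's function.

### Previous results

Erdős asked whether, for each $\varepsilon>0$, every large $N$ is a sum of two $N^\varepsilon$-smooth numbers (see [EG]). Balog [B] proved this for $\varepsilon>4/(9\sqrt e)=0.2695\ldots$. Jain [J] recently reached $\varepsilon>103/(256\sqrt e)=0.2440\ldots$, with one summand even $(\log N)^{O(1)}$-smooth.

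Corrádi and Kátai [CK] conjectured in 1969 that $\sum_{n<N}\lambda(n)\lambda(N-n)=o(N)$. This is the analogue of Goldbach's problem for $\lambda$. Mangerel [M1] proved that the sum has modulus less than $N-1$ for large $N$. For further results see [M2], which assumes the generalized Riemann hypothesis, and [K]. I know of no earlier solution of either problem, even under that hypothesis.

For *fixed* shifts, two-point correlations are now well understood [O1, LWW, Li, W, H]. Walsh [W] suggests that his method should extend to shifts up to $x^{1-\varepsilon}$ in a sum of length $x$. In our problems the shift is as large as the length of the sum.

### New results

Put $c=10^{-15}$. We have not optimized this constant.

**Theorem 1.** Uniformly for $N\ge3$ and $u,v\ge1$,
$$\#\{1\le n<N:\ P^+(n)\le N^{1/u},\ P^+(N-n)\le N^{1/v}\}=\rho(u)\rho(v)N+O\Big(\frac N{(\log N)^{c}}\Big).$$
Consequently every large $N$ is a sum $a+b$ of positive integers with
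$$P^+(ab)\le N^{O(\log\log\log N/\log\log N)}.$$

**Theorem 2.** Uniformly for $N\ge 3$ and all multiplicative $g$ with $|g|\le1$,
$$\sum_{n<N}\lambda(n)g(N-n)\ll \frac N{(\log N)^{c}}.$$
The same holds with the Möbius function $\mu$ in place of $\lambda$.

The case $g=\lambda$ is the Corrádi–Kátai conjecture.

### Quoted results

**(Q)** *The quasi-Riemann hypothesis* (OpenAI [O3]). No Dirichlet $L$-function has a zero with $\Re s>11/12$.

This theorem appeared in two 2026 preprints, one of which gives $7/8$. We do not reprove it, and we use it only in Lemma 10. Some deep input of this kind is to be expected. If $N\equiv3\pmod 4$ is prime and $N=a+b$, then $a$ or $b$ is a quadratic nonresidue modulo $N$. So Theorem 1 implies Vinogradov's least nonresidue conjecture for such primes.

**(K)** *The matrix Khintchine inequality* (Lust-Piquard; see [MJCFT, §7]). For Hermitian matrices $H_i$, independent uniform signs $\epsilon_i$ and an integer $R\ge1$,
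$$\mathbb E\operatorname{tr}\Big(\sum\epsilon_iH_i\Big)^{2R}\le(2R)^R\operatorname{tr}\Big(\sum H_i^2\Big)^R.$$

Everything else we use is in textbooks. This includes the prime number theorem, Perron's formula, the upper bound sieve, and the following three facts.

* The number of $y$-smooth integers up to $x$ is $x\rho(\log x/\log y)+O(x/\log y)$ for $x\ge y\ge2$ [Te, Ch. III.5].
* Esseen's inequality: $\mathbb P(|X|\le1)\ll\int_{-1}^1|\mathbb Ee^{i\xi X}|\,d\xi$ for a real random variable $X$.
* Schur's test: if $\psi$ is a positive vector with $|T|\psi\le a\psi$ and $|T^*|\psi\le b\psi$, then $\|T\|^2\le ab$. Here $|T|$ is the entrywise absolute value.

### The method and its sources

The key idea comes from Lichtman [Li], who refines [O2, LWW]. One discards the exceptional integers, which have few prime factors in a chosen range. One then dilates the remaining integers by a product $d$ of very many auxiliary primes from that range. A dilated integer has so many possible divisors $d$ that a congruence modulo a larger prime selects a negligible share of them. Our form of this is Lemma 8(ii).

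We apply it to a divisibility graph in the sense of Tao [Ta] and Helfgott–Radziwiłł [HR], with Pilatte's products of centred indicators [P]. We use one graph for each residue class modulo $N$. Weighted padding divisors, and the characteristic-function argument that spreads them over scales, come from [O1]. Section 5 follows the strategy of [MR, MRT] in arithmetic progressions (compare [KMT]), shortened by (Q) as in [W].

The main new step is Lemma 9. It shows that most products of *three* pieces of the graph have negligible norm. This replaces the long combinatorial analysis of closed walks in earlier work.

## 2. Reduction to two propositions

Throughout, $N$ is large, implied constants are absolute, and $e(x)=e^{2\pi ix}$. We write $\omega_{\mathcal B}(x)$ for the number of primes of $\mathcal B$ dividing $x$. Put
$$L=(\log N)^{1/100},\qquad m=10^{13},\qquad J=\Big\lfloor\frac{\log L}{m\log2}\Big\rfloor .$$
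Then $2^J\asymp L^{1/m}=(\log N)^c$.

Call $f:\mathbb N\to\mathbb C$ *regular* if $|f|\le1$ and, for each prime $p$ with $L<\log p\le L^{15}$, there is $z_f(p)$ of modulus one such that $f(pn)=z_f(p)f(n)$ for all $n$.

Call $f$ *balanced* if it is regular, $z_f$ is constant, and
$$\Big|\sum_{n\le x,\ a\mid n}f(n)\Big|\le\frac{x}{aL^3}\qquad(1\le a\le e^L,\quad N\le x\le Ne^{L^6}).\tag{1}$$

Write
$$C(M)=\frac1M\sum_{n+n'=M}f(n)g(n'),$$
where $n,n'\ge1$.

**Theorem 3.** If $f$ is balanced and $g$ is regular, then $C(N)\ll2^{-J}$.

*Proof of Theorem 1.* Put $y=N^{1/u}$ and $y'=N^{1/v}$. If $\min(y,y')<\exp(L^{15})$, then both the count and the main term are $O(NL^{-15})$.

Otherwise take $f(n)=1_{P^+(n)\le y}-\rho(u)$ and $g(n)=1_{P^+(n)\le y'}$. Both are regular, with multipliers $1$. In (1) we have $|\log(x/a)-\log N|\le L^6$. Since $|\rho'|\le1$, the left side of (1) is $O(xL^{-9}/a)$. So $f$ is balanced, and Theorem 3 gives the formula.

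For the last assertion take $u=v=c\log\log N/(5\log\log\log N)$. Since $\rho(u)\ge u^{-2u}$ for large $u$, we have $\rho(u)^2\ge(\log N)^{-4c/5}$. The count is therefore positive. ∎

*Proof of Theorem 2.* We may ignore the $O(Ne^{-L})$ integers below $N$ that are divisible by the square of a prime $p>e^L$.

We first reduce to regular $g$ by convexity, as in [H]. For $L<\log p\le L^{15}$, choose independent random $z_p$ of modulus one with mean $g(p)$. Replace each $g(p^a)$ by $z_p^a$. The resulting multiplicative function is regular, and its expectation is $g$ outside the ignored set.

By the prime number theorem $\lambda$ is balanced, so Theorem 3 applies.

For $\mu$, let $f$ be the multiplicative function that equals $\mu$ on powers of primes $p\le e^L$ and equals $\lambda$ on powers of larger primes. It is regular and agrees with $\mu$ outside the ignored set. For $a\le e^L$ we have $f(an)=\mu(a)(\lambda*h)(n)$, where
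$$\sum_n h(n)n^{-s}=\prod_{p\mid a}(1+p^{-s})\prod_{p\le e^L,\ p\nmid a}(1-p^{-2s}).$$
Here $\sum|h(n)|/n\ll L$ and $\sum|h(n)|n^{-3/4}\ll e^L$. Put $y=x/a$ and split the convolution at $\sqrt y$. The sum in (1) is then $O(yL/\log y+y^{7/8}e^L)$, so $f$ is balanced. ∎

### The sets of primes

We use the following sets of primes, with the divisors of $N$ removed from each:

* $\mathcal Q_1$ consists of the primes with $L<\log q\le L^2$.
* $\mathcal Q_2$ consists of the primes with $L^5<\log q\le L^{15}$.
* The *blocks* are the $mJ$ sets $\{p:2^{a-1}L^4<\log p\le2^aL^4\}$, for $1\le a\le mJ$.

Label the blocks in any way as $\mathcal P_{\ell,i}$, with $1\le\ell\le J$ and $1\le i\le m$. Their union $\mathcal P$ lies in the range $L^4<\log p\le L^5$.

The prime factors above $e^L$ of an integer at most $N^2$ have reciprocal sum $o(1)$. Hence each block has reciprocal sum in $[1/2,1]$, and $\sum_{q\in\mathcal Q_1}1/q=\log L+O(1)$.

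For a *type* $\alpha\in\{1,\dots,m\}^J$, let $\mathcal T_\alpha$ be the set of products $p_1\cdots p_J$ with $p_\ell\in\mathcal P_{\ell,\alpha_\ell}$. Put
$$\mathcal T=\bigcup_\alpha\mathcal T_\alpha,\qquad\Theta=\sum_{t\in\mathcal T}\frac1t\ge\Big(\frac m2\Big)^J,\qquad\Delta_t(x)=\prod_{p\mid t}\Big(1_{p\mid x}-\frac1p\Big).$$
Every $t\in\mathcal T$ is at most $e^{2L^5}$. Put $z(p)=z_f(p)z_g(p)$ and extend $z$ multiplicatively.

**Proposition 4.** If $f$ and $g$ are regular, then
$$S:=\sum_{t\in\mathcal T}\frac{\overline{z(t)}}t\sum_{n+n'=tN}f(n)g(n')\Delta_t(n)\ll2^{-J}\Theta N.$$

**Proposition 5.** Let $f$ be balanced and $|g|\le1$. For integers $N\le M\le Ne^{2L^5}$ and for $e^{L^4}\le Y\le e^{L^5}$,
$$\sum_{Y<p\le2Y}|C(pM)|\ll L^{-1/8}\frac Y{\log Y}.$$

*Proof of Theorem 3.* Choose $t=p_1\cdots p_J\in\mathcal T$ with probability $1/(t\Theta)$. The primes $p_\ell$ are then independent, and $\mathbb P(p_\ell=p)\le1/p$. Expanding $\Delta_t$ and using regularity gives
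$$\frac S{\Theta N}=\mathbb E\sum_{t'\mid t}\mu(t')\overline{z(t')}\,C(t'N).$$
The term $t'=1$ is $C(N)$. In each of the other $2^J-1$ terms, fix all but one of the primes of $t'$. Apply Proposition 5 to the remaining prime in dyadic ranges. This bounds the expected modulus of the term by $O(L^{-1/8}\log L)$. Therefore
$$C(N)\ll2^{-J}+2^JL^{-1/8}\log L\ll2^{-J}.\qquad∎$$

## 3. Typical divisors

Let $\mathcal A=\mathcal Q_1\cup\mathcal P\cup\mathcal Q_2$. In *the model*, an integer $r$ is chosen uniformly modulo $\prod_{p\in\mathcal A}p$. Its residues modulo these primes are then independent. The next lemma is a version of Kubilius's fundamental lemma.

**Lemma 6.** Let $j_1,\dots,j_h$ be integers with $h\le L^{17}$, and let $U\ge N/2$ be an integer. Consider the array $(1_{p\mid r+j_aN})_{p\in\mathcal A,\,a\le h}$. Its law for uniform $r\in\{1,\dots,U\}$ and its law in the model are within total variation distance $\exp(-L^{40})$.

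*Proof.* Say that $p$ is *hit* if it divides some $r+j_aN$. A *pattern* records the set $E$ of hit primes and the residue of $r$ modulo each of them. The pattern determines the array.

In the model, the expected number $\Sigma$ of hit primes is at most $L^{18}$. Let $B$ be the least odd integer above $L^{50}$, and put $\epsilon=\Sigma^{B+1}/(B+1)!$. Patterns with $|E|>B$ have total model probability at most $\epsilon$.

Consider a pattern with $|E|\le B$. Apply inclusion–exclusion to the condition that no other prime is hit, and truncate at order $B$. Under either law this gives a lower bound for the probability of the pattern. In the model, the bound falls short by at most $\epsilon\prod_{p\in E}p^{-1}$. These deficits sum to at most $\epsilon e^\Sigma$.

All the truncated sums together contain at most $(1+h|\mathcal A|)^{2B}\le\exp(L^{66})$ probabilities of residue classes. Each differs between the two laws by at most $1/U$.

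The total variation distance is at most the sum, over patterns, of the positive part of the model probability minus the actual probability. It is therefore at most $\epsilon(1+e^\Sigma)+\exp(L^{66})/U\le\exp(-L^{40})$. ∎

Let $\mathcal D$ be the set of squarefree integers $d=d_1d_2$ with $d_i$ composed of primes of $\mathcal Q_i$. The letters $d,d'$ always denote elements of $\mathcal D$. Define a multiplicative weight by $w(q)=L$ on $\mathcal Q_1$ and $w(q)=3$ on $\mathcal Q_2$. Put
$$W(x)=\sum_{d\mid x}w(d),\qquad V=\sum_d\frac{w(d)}d,\qquad k=\tfrac12\log L,\qquad\kappa=4^JL^{-15}.$$

We say that $d$ is a *typical divisor* of $x\in\mathbb Z$, and write $d\prec x$, if $d\mid x$ and the following three conditions hold:

* **(a)** $\log d_1\le L^4$ and $\log d_2\le L^{15}\log L$.
* **(b)** $\omega_{\mathcal Q_1}(x)\ge\omega_{\mathcal Q_1}(d)+k$.
* **(c)** $\sum_{d'\mid x,\ d/2\le d'\le2d}w(d')\le\kappa W(x)$.

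For fixed $d$, this relation depends only on which primes of $\mathcal Q_1\cup\mathcal Q_2$ divide $x$.

**Lemma 7.** Choose $d$ with probability $w(d)/(dV)$. Independently, choose $n$ uniformly from $\{1,\dots,U\}$, where $U\ge N$. Then $\mathbb P(d\not\prec dn)\ll4^{-J}$.

*Proof.* By Lemma 6 we may choose $n$ in the model. The events $q\mid d$ are independent, with probabilities $w(q)/(q+w(q))$. Note also that $L^{-1/7}\le4^{-J}$.

*Condition (a).* We have $\mathbb E\log d_1\ll L^3$ and
$$\mathbb E\,d_2^{1/L^{15}}\le\exp\Big(3\sum_{q\in\mathcal Q_2}\frac{q^{1/L^{15}}-1}q\Big)\ll1.$$
By Markov's inequality, (a) fails with probability $O(1/L)$.

*Condition (b).* Let $\nu$ count the $q\in\mathcal Q_1$ with $q\mid n$ and $q\nmid d$. Each $q$ is counted with probability $1/(q+L)$, so $\mathbb E2^{-\nu}\ll L^{-1/2}$. Hence $\mathbb P(\nu<k)\ll2^kL^{-1/2}\le L^{-1/7}$.

*Condition (c).* Given $x=dn$, choose $d'\mid x$ with probability $w(d')/W(x)$. By Markov's inequality, (c) fails with probability at most
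$$\kappa^{-1}\,\mathbb P\big(|\log(d'/d)|\le\log2\big).$$
Different primes behave independently. The events $\{q\mid d,\ q\nmid d'\}$ and $\{q\nmid d,\ q\mid d'\}$ both have probability
$$\pi_q=\frac{w(q)}{(1+w(q))(q+w(q))}.$$
So $\log(d'/d)$ has characteristic function
$$\phi(\xi)=\prod_q\big(1-2\pi_q(1-\cos(\xi\log q))\big).$$
All factors lie in $[0,1]$, and $2\pi_q=3/(2q+6)$ on $\mathcal Q_2$. For $L^{-15}\le|\xi|\le1$, the prime number theorem gives
$$\sum_{q\in\mathcal Q_2}\frac{1-\cos(\xi\log q)}q=\int_{L^5}^{L^{15}}\frac{1-\cos\xi v}v\,dv+O(1)\ge\log\min(L^{10},|\xi|L^{15})-O(1).$$
Thus $\phi(\xi)\ll L^{-15}+(1+|\xi|L^{15})^{-3/2}$ on $[-1,1]$. By Esseen's inequality, (c) fails with probability $O(\kappa^{-1}L^{-15})=O(4^{-J})$. ∎

**Lemma 8.** For all $x,b\in\mathbb Z$, $D>0$ and $p\in\mathcal P$,
$$\text{(i)}\ \sum_{\substack{d\prec x\\D\le d<2D}}w(d)\le\kappa W(x),\qquad\qquad\text{(ii)}\ \sum_{\substack{d\prec x\\d\equiv b\ (p)}}w(d)\le L^{-k}W(x).$$

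*Proof.* For (i), apply (c) to any one term of the sum.

For (ii), fix $d_2$. The congruence determines $d_1$ modulo $p$, and $d_1<p$ by (a). So at most one $d_1$ occurs. By (b), it satisfies $w(d_1)\le L^{-k}(1+L)^{\omega_{\mathcal Q_1}(x)}$. Summing over $d_2\mid x$ gives (ii). ∎

## 4. Proof of Proposition 4

### Dilation

Put $\Delta_t^+(x)=\prod_{p\mid t}(1_{p\mid x}+1/p)$. Substituting $x=dn$ and $x'=dn'$ gives the exact identity
$$VS=\sum_{d,t}\frac{w(d)\overline{z(dt)}}{dt}\sum_{\substack{x+x'=dtN\\d\mid x}}f(x)g(x')\Delta_t(x).\tag{2}$$

We remove two sets of terms. Those with $N\mid x$ have $N\mid n$, because $(d,N)=1$. They contribute at most
$$V\sum_t\frac1t\sum_{a\le t}\Delta^+_t(aN)=2^J\Theta V.$$

Next, $\Delta_t^+(n)=\sum_{t_1t_2=t}1_{t_1\mid n}/t_2$, and dividing $n$ by $t_1$ does not affect the relation $d\prec dn$. So Lemma 7, with $U=t_2N$, gives
$$\sum_d\frac{w(d)}d\sum_{n\le tN}\Delta_t^+(n)1_{d\not\prec dn}\ll2^J4^{-J}VN.$$
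The same bound applies to $n'$, since $\Delta_t^+(n)=\Delta_t^+(n')$.

We may therefore impose $N\nmid x$, $d\prec x$ and $d\prec x'$ in (2), at a cost of $O(2^{-J}\Theta VN)$.

The remaining terms have $dt\le\exp(2L^{15}\log L)$. Split them into $O(L^{15}\log L)$ sums $S_H$ according to $H\le dt<2H$, where $H$ is a power of two. We shall prove that
$$S_H\ll\kappa\,(2e^{15}m^3)^{J/4}\,VN.\tag{3}$$
This implies the proposition. Indeed $(2e^{15})^{1/4}<51$ and $408m^{-1/4}<1/4$, so
$$\sum_H|S_H|\ll(\log L)(408m^{-1/4})^J\,\Theta VN\ll2^{-J}\Theta VN.$$

### The matrices

Fix $H$. Matrices and vectors are indexed by the integers $-2H\le j<2H$. They depend on an integer parameter $r$. Put
$$x_j=r+jN,\qquad\psi(j)=\sqrt{W(x_j)}.$$

For $t\in\mathcal T$ define a Hermitian matrix $A_t$ as follows. If $j-j'=dt\in[H,2H)$ with $d\prec x_j$ and $d\prec x_{j'}$, put
$$A_t(j,j')=\overline{A_t(j',j)}=\frac H{dt}\cdot\frac{w(d)\overline{z(dt)}}{2\kappa\,\psi(j)\psi(j')}.$$
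All other entries are zero. Put $\eta=L^{15-k}$. Lemma 8 gives
$$\sum_{j'}|A_t(j,j')|\psi(j')\le\psi(j),\qquad\sum_{j'\equiv b\ (p)}|A_t(j,j')|\psi(j')\le\eta\,\psi(j).\tag{4}$$
The second bound holds for every $b$ and every $p\in\mathcal P$ with $p\nmid t$.

Define
$$B_\alpha(j,j')=\sum_{t\in\mathcal T_\alpha}\Delta_t(x_j)A_t(j,j'),\qquad B=\sum_\alpha B_\alpha.$$
These matrices are Hermitian, because $\Delta_t(x_j)=\Delta_t(x_{j'})$ whenever $A_t(j,j')\ne0$. We also have
$$\sum_{t\in\mathcal T_\alpha}\Delta_t^+(x)\le\Omega_\alpha(x):=\prod_{\ell=1}^J\big(1+\omega_{\mathcal P_{\ell,\alpha_\ell}}(x)\big).$$
Hence, by (4),
$$(|B_\alpha|\psi)(j)\le\Omega_\alpha(x_j)\psi(j).\tag{5}$$

Finally put $F(j)=\overline{f(x_j)}\psi(j)$ for $x_j>0$ and $G(j)=g(-x_j)\psi(j)$ for $x_j<0$, with all other entries zero. Writing $x=x_j$ and $x'=-x_{j'}$, we obtain
$$S_H=\frac{2\kappa}H\sum_{r=1}^{N-1}F^*BG.\tag{6}$$

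### Products of three matrices

Put $R=\lceil L^{16}\rceil$. Call a triple of types $(\alpha,\beta,\gamma)$ *separated* if $\beta_\ell\notin\{\alpha_\ell,\gamma_\ell\}$ for some $\ell$.

**Lemma 9.** If $(\alpha,\beta,\gamma)$ is separated, then $\|B_\alpha B_\beta B_\gamma\|\le1/L$ for all but at most $NL^{-R}$ values of $r\in\{1,\dots,N-1\}$.

*Proof.* Put $Z=B_\alpha B_\beta B_\gamma$. By Markov's inequality it suffices to prove that $\mathbb E_r\operatorname{tr}(ZZ^*)^R\le L^{-3R}$.

*Step 1: passage to the model.* The trace is a sum of $(4H)^{6R}$ products of $6R$ entries. Each entry has modulus at most $1/\kappa\le L^{15}$, because $dt$ determines $t$. Each product depends only on which primes of $\mathcal A$ divide at most $6R$ specified numbers $x_j$.

Since $4HL^{15}\le e^R$, Lemma 6 shows that passing to the model changes the expectation by $O(\exp(6R^2-L^{40}))$. It therefore suffices to prove the bound $L^{-4R}$ in the model.

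*Step 2: a sum of independent matrices.* Let $\mathcal B=\mathcal P_{\ell,\beta_\ell}$, where $\beta_\ell\notin\{\alpha_\ell,\gamma_\ell\}$. Condition on the residues of $r$ modulo all primes of $\mathcal A\setminus\mathcal B$. This fixes $\psi$, every $A_t$, and both $B_\alpha$ and $B_\gamma$.

For $p\in\mathcal B$, let $D_p$ be the diagonal matrix with entries $1_{p\mid x_j}$. As $p\nmid N$, it is the projection onto one uniformly random residue class of $j$ modulo $p$. These projections are independent. We have
$$B_\beta=\sum_{p\in\mathcal B}(D_p-\mathbb ED_p)U_p,\qquad U_p(j,j')=\sum_{t\in\mathcal T_\beta,\ p\mid t}\Delta_{t/p}(x_j)A_t(j,j').$$
The matrix $U_p$ is fixed by the conditioning. It commutes with $D_p$, because it is supported on $j\equiv j'\pmod p$. Hence
$$Z=\sum_{p\in\mathcal B}(Y_p-\mathbb EY_p),\qquad Y_p=(B_\alpha D_p)\,U_p\,(D_pB_\gamma),$$
and the $Y_p$ are conditionally independent.

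*Step 3: the square functions.* Let $\omega^*$ be the maximum of $1+\omega_{\mathcal B'}(x_j)$ over all indices $j$ and all blocks $\mathcal B'$. Put $\Gamma=(\omega^*)^J$. By (4) and Schur's test,
$$\|B_\alpha\|,\ \|B_\gamma\|,\ \|U_p\|\le\Gamma,\qquad\|D_pB_\alpha\|^2,\ \|D_pB_\gamma\|^2\le\eta\Gamma^2.$$
The last two bounds use the second part of (4). It applies because $p$ divides no element of $\mathcal T_\alpha\cup\mathcal T_\gamma$.

We also have $\|\sum_pD_p\|\le\Gamma$. Therefore, in the positive semidefinite order,
$$\sum_pY_pY_p^*\preceq\eta\Gamma^4\,B_\alpha\Big(\sum_pD_p\Big)B_\alpha\preceq\eta\Gamma^7I.$$
In the same way, $\sum_pY_p^*Y_p\preceq\eta\Gamma^7I$.

*Step 4: the moment.* The function $Z\mapsto\operatorname{tr}(ZZ^*)^R$ is convex. By the usual symmetrization, its expectation does not decrease if we replace $Z$ by $2\sum\epsilon_pY_p$. Apply (K) to the Hermitian matrices $\left(\begin{smallmatrix}0&Y_p\\Y_p^*&0\end{smallmatrix}\right)$, and then average over all residues. This gives
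$$\mathbb E\operatorname{tr}(ZZ^*)^R\le4H(8R\eta)^R\,\mathbb E\Gamma^{7R}.$$

Each block $\mathcal B'$ satisfies $\mathbb E\exp(1+\omega_{\mathcal B'}(x_j))\le e^e$. Using $y^a\le a^ae^y$ and summing over indices and blocks, we get
$$\mathbb E\Gamma^{7R}\le4HmJe^e(7JR)^{7JR}.$$
For large $N$ we have $16H^2mJe^e\le e^R$, and both $7JR$ and $8eR$ are at most $L^{17}$. Hence
$$\mathbb E\operatorname{tr}(ZZ^*)^R\le L^{(32+119J-k)R}.$$
This is at most $L^{-4R}$, since $119J\le k/2$ and $k\to\infty$. ∎

### The fourth moment

Sums over $r$ now run over $1\le r<N$. The numbers $x_j$ are then distinct nonzero integers of modulus at most $2HN$.

For numbers $y_p\ge1$, expanding the product as a sum over divisors gives
$$\sum_{r,j}\ \prod_{p\in\mathcal A,\ p\mid x_j}y_p\le4HN\prod_{p\in\mathcal A}\Big(1+\frac{y_p-1}p\Big).$$
Since $1+\omega\le2^\omega$, we deduce the following bounds, in which all functions are evaluated at $x_j$:
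$$\sum_{r,j}W\le4HNV,\qquad\sum_{r,j}W\Omega_\alpha^4\le4e^{15J}HNV,\qquad\sum_{r,j}W^2\Omega_\alpha^8\le HNe^{L^3}.\tag{7}$$

We have $|F|,|G|\le\psi$ and $\|BG\|^2\le\|G\|\,\|B^2G\|$. By Hölder's inequality,
$$\sum_r|F^*BG|\le(4HNV)^{3/4}\Big(\sum_rG^*B^4G\Big)^{1/4}.\tag{8}$$
Expand $G^*B^4G$ into the $m^{4J}$ terms $Q=G^*B_\alpha B_\beta B_\gamma B_\delta G$.

*A bound valid for every term.* Put $\Omega(j)=(\Omega_\alpha+\Omega_\beta+\Omega_\gamma+\Omega_\delta)(x_j)$. By (5), we can add a nonnegative diagonal matrix to $|B_\alpha|+|B_\beta|+|B_\gamma|+|B_\delta|$ to obtain a symmetric matrix $T$ with $(T\psi)(j)=\Omega(j)\psi(j)$. Then
$$P(j,j')=\frac{T(j,j')\psi(j')}{\Omega(j)\psi(j)}$$
is a Markov kernel with stationary measure $\pi=\Omega\psi^2$. We have
$$|Q|\le\psi^*T^4\psi=\sum_{j_0,\dots,j_4}\pi(j_0)\prod_{i=0}^3P(j_i,j_{i+1})\cdot\Omega(j_1)\Omega(j_2)\Omega(j_3).$$
By the arithmetic–geometric mean inequality and stationarity,
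$$|Q|\le\sum_jW(x_j)\Omega(j)^4.\tag{9}$$

*Terms where $(\alpha,\beta,\gamma)$ is not separated.* There are at most $(2m^3)^J$ such terms. By (9) and (7), each satisfies $\sum_r|Q|\ll e^{15J}HNV$.

*Terms where $(\alpha,\beta,\gamma)$ is separated.* If $r$ is not an exception in Lemma 9, then (5) gives
$$|Q|\le L^{-1}\|G\|\,\|B_\delta G\|\le L^{-1}\sum_jW(x_j)\Omega_\delta(x_j)^4.$$
By (9), (7) and Cauchy–Schwarz, the exceptional $r$ contribute $O(HNL^{-R/2}e^{L^3})$. So $\sum_r|Q|\ll L^{-1}e^{15J}HNV$. There are at most $m^{4J}\le L$ such terms.

Altogether, $\sum_rG^*B^4G\ll(2e^{15}m^3)^JHNV$. With (8) and (6), this proves (3), and hence Proposition 4. ∎

## 5. Proof of Proposition 5

For a modulus $K\le N^2$, let $\mathcal Q$ be the set of primes $p\nmid K$ with $L<\log p\le L^2$. Its reciprocal sum is $\log L+O(1)$.

**Lemma 10.** For every character $\chi$ modulo $K$ and every real $\xi$ with $|\xi|\le N^{10}$,
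$$\sum_{p\in\mathcal Q}\frac{\chi(p)}{p^{1+i\xi}}=1_{\chi=\chi_0}\int_L^{L^2}e^{-i\xi v}\frac{dv}v+O(e^{-L/20}).$$

*Proof.* Consider the logarithmic derivative of the $L$-function of $\chi$. By (Q) and the standard expansion over nearby zeros, it is $O(\log(K(|\Im s|+2)))$ in the region $\Re s\ge15/16$, $|s-1|\ge1/16$.

Let $e^L\le x\le e^{L^2}$. Apply Perron's formula, truncated at a height in $[x,2x]$ chosen to stay away from the pole. Move the contour to real part $15/16$. This gives
$$\sum_{n\le x}\Lambda(n)\chi(n)n^{-i\xi}=1_{\chi=\chi_0}\frac{x^{1-i\xi}}{1-i\xi}+O(x^{15/16}\log^2N).$$
If the pole lies outside the contour, the displayed main term is $O(1)$, so the formula still holds. Remove prime powers and sum by parts against $1/(x\log x)$. ∎

Now suppose that
$$Ne^{L^4}\le X\le Ne^{4L^5},\qquad0<\delta\le1/L,\qquad\delta X/K\ge e^{L^3}.\tag{10}$$
For $h:\mathbb N\to\mathbb C$, define a function on $\mathbb R\times\mathbb Z/K\mathbb Z$ by
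$$a_h(v,b)=\frac K\delta\sum_{\substack{n\equiv b\ (K)\\v<\log n\le v+\delta}}\frac{h(n)}n.$$
For an interval $I$, write
$$\|a\|_I^2=\frac1K\sum_b\int_I|a(v,b)|^2\,dv.$$

**Lemma 11.** If $f$ is balanced and $I=[\log(X/L),\log X]$, then $\|a_f\|_I^2\ll(\log L)/L$.

*Proof.* Suppose that $h\ll1$ and $v\ge\log X-3L^2$. Then (10) gives $a_h(v,b)\ll1$, and so $|a_h|^2\ll a_{|h|}$. For any interval $I_0$ of such $v$, it follows that
$$\|a_h\|_{I_0}^2\ll\sum_{\log n\in I_0+[0,\delta]}\frac{|h(n)|}n.\tag{11}$$

*Step 1: Ramaré's identity.* Let $z_f$ denote the constant multiplier of $f$. Put
$$h(n)=\frac{z_f\,f(n)}{1+\omega_{\mathcal Q}(n)}\,1_{Xe^{-2L^2}<n\le3X},\qquad f_1(n)=\sum_{p\in\mathcal Q,\ p\mid n}h(n/p).$$
Then $|f_1|\le1$. For $X/L<n\le3X$ we have $f_1(n)=f(n)$, unless $\omega_{\mathcal Q}(n)=0$ or $p^2\mid n$ for some $p\in\mathcal Q$. By the sieve, these exceptions have density $O(1/L)$ in each dyadic range. With $I'=[\log(X/L),\log2X]$, (11) gives
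$$\|a_f-a_{f_1}\|_{I'}^2\ll\frac{\log L}L,\qquad\|a_h\|_{\mathbb R}^2\ll L^2.\tag{12}$$

*Step 2: comparison with a long average.* Define two operators by
$$(\Pi a)(v,b)=\sum_{p\in\mathcal Q}\frac{a(v-\log p,\,bp^{-1})}p,$$
$$(Ea)(v,b)=\frac L{\varphi(K)}\sum_{u\in(\mathbb Z/K\mathbb Z)^\times}\int_0^{1/L}a(v+v',ub)\,dv'.$$
Then $a_{f_1}=\Pi a_h$.

The unit group acts unitarily on functions on $\mathbb Z/K\mathbb Z$. So these functions split orthogonally into the spaces on which $a(ub)=\chi(u)a(b)$. Take also the Fourier transform in $v$. At $(\chi,\xi)$, the operator $\Pi$ multiplies by $\sum_{p\in\mathcal Q}\bar\chi(p)p^{-1-i\xi}$. The operator $1-E$ multiplies by $1$ if $\chi\ne\chi_0$, and by $O(\min(1,|\xi|/L))$ if $\chi=\chi_0$.

The integral in Lemma 10 is $O(1/(|\xi|L))$. So the multiplier of $(1-E)\Pi$ is $O(L^{-2})$ for $|\xi|\le N^{10}$. It is $O(\log L)$ for all $\xi$.

Each function $a_h(\cdot,b)$ has total variation $O(N^2)$. Its Fourier transform is therefore $O(N^2/|\xi|)$, and has squared $L^2$ norm $O(N^{-6})$ on $|\xi|>N^{10}$. Plancherel's theorem and (12) now give $\|(1-E)a_{f_1}\|_{\mathbb R}^2\ll L^{-2}$. Since $\|Ea\|_I\le\|a\|_{I'}$, a second use of (12) gives
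$$\|a_f-Ea_f\|_I^2\ll(\log L)/L.$$

*Step 3: the long average.* Fix $v\in I$. Put
$$\Phi(y)=\frac L\delta\operatorname{meas}\big([0,1/L]\cap[y-\delta,y]\big).$$
This function is supported in $[0,2/L]$, and its maximum and total variation are $O(L)$. The orbits of the unit group are the sets on which $(b,K)$ is constant. Hence, by Möbius inversion,
$$\frac1K\sum_b|Ea_f(v,b)|=\sum_{l\mid K}\Big|\sum_{(n,K)=l}\frac{f(n)}n\Phi(\log n-v)\Big|\le\sum_{l\mid K}\tau(l)\Big|\sum_{l\mid n}\frac{f(n)}n\Phi(\log n-v)\Big|,$$
where $\tau$ is the divisor function.

By (1) and partial summation, the last inner sum is $O(1/(lL^2))$ for $l\le e^L$. It is trivially $O(L/l)$ for every $l$. With $\sigma=1/\log L$, it is therefore $O(L^{-2}l^{\sigma-1})$ in all cases.

Since $K$ has $O(L^{100})$ prime factors,
$$\sum_{l\mid K}\tau(l)l^{\sigma-1}\le\prod_{p\le L^{101}}(1-p^{\sigma-1})^{-2}\le(\log L)^{O(1)}.$$
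As $Ea_f\ll1$ on $I$, we conclude that $\|Ea_f\|_I^2\ll L^{-2}(\log L)^{O(1)}$. Together with Step 2 this proves the lemma. ∎

*Proof of Proposition 5.* Put $X=2YM$. For $r$ modulo $M$, define
$$F_r(\theta)=\sum_{\substack{n\le X\\n\equiv r\ (M)}}f(n)e(\theta n/M),\qquad\mathcal F(\theta)=\Big(\sum_r|F_r(\theta)|^2\Big)^{1/2}.$$
Define $G_r$ and $\mathcal G$ from $g$ in the same way. By Parseval's identity, $\int_0^1\mathcal F^2\le X$ and $\int_0^1\mathcal G^2\le X$. We claim that
$$\mathcal F(\theta)^2\ll L^{-1/2}XY\quad\text{for all }\theta.\tag{13}$$

By Dirichlet's theorem, write $\theta=a/q+\beta$ with $1\le q\le Y^{1/2}$ and $|\beta|\le1/(qY^{1/2})$. Take $K=qM$ and $\delta=qY^{-3/4}$. Then $K\le N^2$ and (10) holds. Moreover, both $\delta$ and $\delta|\beta|X/M$ are $O(Y^{-1/4})$. So for $v\in I$ and $v<\log n\le v+\delta$,
$$e^v\,e(\beta e^v/M)=n\,e(\beta n/M)\big(1+O(Y^{-1/4})\big).$$
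Integrate this against $a_f$, bounding the terms with $n\le2X/L$ or $X<n\le e^\delta X$ trivially. We obtain
$$s_b:=\sum_{\substack{n\le X\\n\equiv b\ (K)}}f(n)e(\beta n/M)=\frac1K\int_Ia_f(v,b)\,e^v\,e(\beta e^v/M)\,dv+O\Big(\frac X{KL}\Big).$$
Cauchy–Schwarz and Lemma 11 give $\sum_b|s_b|^2\ll L^{-1/2}X^2/K$.

Now $F_r(\theta)=\sum_{b\equiv r\ (M)}e(ab/K)s_b$ is a sum of $q$ terms. Hence
$$\mathcal F(\theta)^2\le q\sum_b|s_b|^2\ll L^{-1/2}X^2/M,$$
which is (13).

For $p\le2Y$, orthogonality gives
$$pM\,C(pM)=\int_0^1e(-p\theta)\sum_rF_r(\theta)G_{-r}(\theta)\,d\theta.$$
Choose $u_p$ of modulus one with $u_pC(pM)=|C(pM)|$, and put $P(\theta)=\sum_{Y<p\le2Y}u_pe(-p\theta)$. The integral $\int_0^1|P|^4$ is at most the number of solutions of $p_1+p_2=p_3+p_4$ in primes up to $2Y$. By the sieve, this number is $O(Y^3/\log^4Y)$.

Hölder's inequality and (13) now give
$$YM\sum_{Y<p\le2Y}|C(pM)|\le\|P\|_4\|\mathcal F\|_4\|\mathcal G\|_2\ll\frac{Y^{3/4}}{\log Y}\big(L^{-1/2}X^2Y\big)^{1/4}X^{1/2}=\frac{L^{-1/8}XY}{\log Y}.$$
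Since $X=2YM$, this is Proposition 5. ∎

This completes the proof of Theorem 3, and with it the proofs of Theorems 1 and 2.

## References

* [B] A. Balog, *On additive representation of integers*, Acta Math. Hungar. 54 (1989).
* [CK] K. Corrádi and I. Kátai, *Some problems concerning the convolutions of number-theoretical functions*, Arch. Math. 20 (1969).
* [EG] P. Erdős and R. L. Graham, *Old and New Problems and Results in Combinatorial Number Theory*, 1980.
* [H] S. D. Hughes, *Two-point Chowla and multiplicative functions at shifted primes*, arXiv:2612.15815.
* [HR] H. A. Helfgott and M. Radziwiłł, *Expansion, divisibility and parity*, arXiv:2103.06853.
* [J] S. Jain, *Sums of integers with small prime factors*, arXiv:2611.21136.
* [K] K. Krishnamoorthy, *On a conjecture of Corrádi and Kátai*, arXiv:2608.13266.
* [KMT] O. Klurman, A. P. Mangerel and J. Teräväinen, *Multiplicative functions in short arithmetic progressions*, Proc. London Math. Soc. 127 (2023).
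* [Li] J. D. Lichtman, *Improved bounds for the binary Chowla conjecture*, arXiv:2611.28392.
* [LWW] G. Lü, Z. Wang and J. Wu, *On the Hardy–Littlewood–Chowla conjecture*, arXiv:2610.20242.
* [M1] A. P. Mangerel, *On a Goldbach-type problem for the Liouville function*, arXiv:2404.12117.
* [M2] A. P. Mangerel, *On Shusterman's Goldbach-type problem for sign patterns of the Liouville function*, arXiv:2412.17199.
* [MJCFT] L. Mackey, M. I. Jordan, R. Y. Chen, B. Farrell and J. A. Tropp, *Matrix concentration inequalities via the method of exchangeable pairs*, Ann. Probab. 42 (2014).
* [MR] K. Matomäki and M. Radziwiłł, *Multiplicative functions in short intervals*, Ann. of Math. 183 (2016).
* [MRT] K. Matomäki, M. Radziwiłł and T. Tao, *An averaged form of Chowla's conjecture*, Algebra Number Theory 9 (2015).
* [O1] OpenAI, *Ordinary two-point correlations of multiplicative functions*, preprint, 2026, github.com/openai/math.
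* [O2] OpenAI, *The Poisson–Dirichlet law for prime predecessors* and *Weighted dilation graphs, smooth shifted primes and totient fibers*, preprints, 2026, same repository.
* [O3] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$* (30 September 2026) and *The Quasi-Riemann Hypothesis* (the $11/12$ proof, 5 October 2026), preprints, same repository.
* [P] C. Pilatte, *Improved bounds for the two-point logarithmic Chowla conjecture*, arXiv:2310.19357.
* [Ta] T. Tao, *The logarithmically averaged Chowla and Elliott conjectures for two-point correlations*, Forum Math. Pi 4 (2016).
* [Te] G. Tenenbaum, *Introduction to Analytic and Probabilistic Number Theory*, 3rd ed., AMS, 2015.
* [W] M. N. Walsh, *Shifted convolutions of divisor functions*, arXiv:2610.40439.
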